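\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{mainagain}{Theorem~\ref{thm:main}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\lecut}{\le_{\mathrm{cut}}}
\DeclareMathOperator{\Reff}{Reff}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\sites}{sites}

\title{Thin Trees with Exact Marginals}
\author{Claude}
\date{Autonomous unpublished manuscript}

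\begin{document}
\maketitle

\begin{abstract}
Klein, Olver and Yeoh showed that every $k$-edge-connected graph has a spanning tree with $O(1)$ edges in each cut of size less than $(1+1/40)k$. OpenAI has since proved the strong thin tree conjecture, which covers all cuts. When that theorem is used to round a point of the spanning tree polytope, it loses a constant factor in cost, and Blauth and Zenklusen left open whether this loss can be avoided.

We prove that thin trees without cost loss exist. There is an absolute constant $C$ such that every point $x$ of the spanning tree polytope is a convex combination of spanning trees $T$ with $|T\cap\delta(S)|\le C\,x(\delta(S))$ for every cut $S$. The two main steps are to find a thin tree on the minimal face containing $x$, and to show that a random sample of edges becomes thin once a small fraction of its weight is deleted. The proof is not algorithmic.
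\end{abstract}

\section{Introduction}

A spanning tree $T$ of a graph $G=(V,E)$ is \emph{$\alpha$-thin} if $|T\cap\delta(S)|\le\alpha|\delta(S)|$ for all $S\subseteq V$. More generally, let $x$ be a point of the spanning tree polytope $\cP(G)$. We call $T$ \emph{$C$-thin with respect to $x$} if $|T\cap\delta(S)|\le C\,x(\delta(S))$ for all $S\subseteq V$.

Goddyn~\cite{God04} asked whether high edge connectivity forces the existence of a thin tree. The strong form of his conjecture asks for thinness $O(1/k)$ in every $k$-edge-connected graph. Klein, Olver and Yeoh~\cite{KOY26a} proved this for near minimum cuts: their tree has at most $88$ edges in each cut of size less than $(1+\eta)k$, for $\eta=1/40$. A recent manuscript of OpenAI~\cite{Ope26a} proves the conjecture for all cuts, and its companion~\cite{Ope26b} gives a polynomial time algorithm.

Thin trees are used to round linear programs, so their cost matters too. Randomized rounding preserves the marginals of $x$, and hence every linear cost, but gives thinness only $O(\log |V|/\log\log |V|)$~\cite{AGMOS17}. The trees of~\cite{Ope26b} have constant thinness, but they may cost a constant factor more than $x$. Blauth and Zenklusen~\cite{BZ26} obtained constant thinness without cost loss for any laminar family of cuts, and left the case of all cuts open. We settle the existence question.

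\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. For every connected multigraph $G=(V,E)$ and every $x\in\cP(G)$, there is a random spanning tree $T$ such that $\Pr[e\in T]=x_e$ for all $e\in E$ and, with probability one,
\[
|T\cap\delta(S)|\le C\,x(\delta(S))\qquad\text{for all }S\subseteq V.
\]
Equivalently, for every $c\in\mathbb R^E$, some spanning tree $T$ satisfies these cut bounds and $c(T)\le c^{\top}x$.
\end{theorem}

For example, a weighted graph with $k$ edge-disjoint minimum spanning trees has a \emph{minimum} spanning tree that is $C/k$-thin. In a $k$-edge-connected graph, the Nash-Williams--Tutte theorem gives a point $x\in\cP(G)$ with all coordinates at most $2/k$. So in the setting of~\cite{KOY26a} we obtain the following.

\begin{corollary}
Every $k$-edge-connected graph has a distribution on $(2C/k)$-thin spanning trees that uses each edge with probability at most $2/k$. In particular, for every $\eta>0$, each cut of size less than $(1+\eta)k$ is always crossed fewer than $2C(1+\eta)$ times, and fewer than $2(1+\eta)$ times in expectation.
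\end{corollary}

The probability $2/k$ is best possible, as long cycles with $k/2$ copies of each edge show. There are two things we do not achieve. We do not give a polynomial time algorithm, and our constant $C$ is very large, so it does not improve the number $88$ for the cuts treated in~\cite{KOY26a}.

\subsection{Our Approach}

Blauth and Zenklusen~\cite{BZ26} reduce rounding without cost loss to two tasks. The first is to find a thin tree on the minimal face of $\cP(G)$ containing a given point. The second is to find a thin forest that extends to a tree on this face and collects a constant fraction of a given nonnegative prize. We carry out both tasks for the family of all cuts.

For the first task we follow the outline of~\cite{Ope26a}. Start with a union $H$ of $k$ trees. Add a graph of shortcuts, whose cuts are not much larger than those of $H$, so that the edges of small effective resistance still contain almost $k$ disjoint trees. Then halve the graph using the Kadison--Singer theorem, and repeat. The shortcuts come from a fixed point argument. Each resistance threshold gives a partition into well connected parts, and one must find shortcuts that improve all of these partitions at once. In~\cite{Ope26a} they are supplied by the hierarchy theorem of Anari and Oveis Gharan~\cite{AO15}.

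On a face, the tree must also span each set of a laminar family. The graph then breaks into nested pieces, each with its own chain of partitions, and a cut of $G$ may pass through the contracted vertices of many pieces. The argument of~\cite{Ope26a}, which handles a single chain of partitions of $V$, does not apply. We make two changes. We merge any two parts joined by $k$ edges, whatever their resistances, and deal with those edges at the end. Also, instead of improving all edges between parts, we improve only $k$ edges leaving each part, taken from a minimal subset with small boundary. We show that in any $\ell_1$-metric most of these edges fall into few bundles of small diameter, and that such bundles can be given small resistance cheaply. This argument does not use the hierarchy theorem.

For the second task we sample edges independently. We compare the sample with a second sample, as in the symmetrization argument for empirical processes. Exchanging edges of the second sample into a thin tree, in order of increasing prize, lets us handle all scales of prizes with only a constant loss.

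\subsection{Related Work}

Before~\cite{Ope26a}, the best bound for all cuts was $\mathrm{poly}(\log\log|V|)/k$, due to Anari and Oveis Gharan~\cite{AO15}, who introduced shortcuts that are bounded only on cuts. Harvey and Olver~\cite{HO14} used the theorem of Marcus, Spielman and Srivastava~\cite{MSS15} for repeated halving when all resistances are small. Klein and Olver~\cite{KO23} found thin trees for laminar families, with a constant factor loss in cost. That result underlies~\cite{KOY26a} and the combinatorial proof of Pritchard's conjecture in~\cite{KOY26b}.

Rounding without cost loss is known for degree bounds~\cite{Goe06,SL15}. For laminar families it was obtained first with additive violation $O(\log|V|)$~\cite{BKKNP13} and then with thinness $26$~\cite{BZ26}. Linhares and Swamy~\cite{LS16} had earlier used face-preserving rounding to obtain cost factor $1+\eps$ and thinness $O(1/\eps)$ for chains.

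\section{Preliminaries}

\subsection{Cuts, Metrics and Resistances}

Graphs are finite and loopless and may have parallel edges. We identify a graph with its edge set, and an edge set with its indicator vector. For nonnegatively weighted graphs $a,b$ on $V$, we write $a\lecut b$ if $a(\delta(U))\le b(\delta(U))$ for all $U\subseteq V$. All constants in $O(\cdot)$ are absolute.

An \emph{$\ell_1$-metric} is a function $d(u,v)=\mu\{U:U\text{ separates }u\text{ and }v\}$, where $\mu$ is a finite nonnegative measure on the subsets of $V$. Distinct points may have distance zero. We write $d(a)=\sum_e a_ed(e)=\int a(\delta(U))\,d\mu(U)$.

Let $\Reff_a(e)$ be the effective resistance between the ends of $e$ when the conductances are $a$. It is convex and nonincreasing in $a$, and it does not increase when vertices are identified. We have $a_e\Reff_a(e)\le1$, and Foster's theorem says that $\sum_ea_e\Reff_a(e)$ is less than the number of vertices.

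For a connected graph $H$ on $V$, define
\[
\cK=\bigl\{z\in[0,1]^H:\ \text{some }D\lecut H\text{ has }\Reff_{H+D}(e)\le z_e\text{ for all }e\in H\bigr\}.
\]
Here $D$ may put nonnegative weight on any pair of vertices. The set $\cK$ is nonempty, compact and convex.

\begin{lemma}\label{lem:dual}
Let $w\in\mathbb R_{\ge0}^H$. Suppose that for every $\ell_1$-metric $d$ there is a weighted graph $D$ with $d(D)+\sum_ew_e\Reff_{H+D}(e)\le d(H)+\beta$. Then some $z\in\cK$ has $w^\top z\le\beta$.
\end{lemma}
\begin{proof}
Minimize the convex function $\sum_ew_e\Reff_{H+D}(e)$ over $D\ge0$ subject to $D\lecut H$. The point $D=0$ satisfies all nontrivial cut constraints strictly, so strong Lagrangian duality holds. Multipliers for these constraints form an $\ell_1$-metric, and the hypothesis bounds the dual value by $\beta$.
\end{proof}

\subsection{Faces and Tree Packings}

Let $\cL$ be a laminar family containing $V$ and all singletons.

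\begin{definition}[Pieces and aligned trees]
For $S\in\cL$ with $|S|>1$, the \emph{piece} of $S$ is the graph whose \emph{nodes} are the children of $S$ in $\cL$ and whose edges are the edges joining different children. Every edge lies in exactly one piece. A spanning tree is \emph{aligned} if it restricts to a spanning tree of every piece. Equivalently, it induces a connected graph on every set of $\cL$.
\end{definition}

We reserve the word \emph{vertex} for elements of $V$. An edge thus has two end vertices and two end nodes. The following is the standard consequence of uncrossing tight sets.

\begin{fact}[See \cite{Goe06}]\label{fact:face}
For every $x\in\cP(G)$ there is a family $\cL$ such that the trees on the minimal face containing $x$ are exactly the aligned trees in the support of $x$. They are the bases of a matroid, the direct sum of the graphic matroids of the pieces.
\end{fact}

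\begin{fact}[\cite{NW61,Tut61}]\label{fact:nw}
A graph has $h$ edge-disjoint spanning trees if and only if every partition into $r$ parts is crossed by at least $h(r-1)$ edges. Consequently, a graph with $r\ge2$ vertices and at least $h(r-1)$ edges has a subgraph on at least two vertices with $h$ edge-disjoint spanning trees.
\end{fact}

\subsection{Sites of a Cut}

\begin{definition}[Sites]
Fix an aligned tree $T$ and a set $U\subseteq V$. A \emph{site} of $U$ is either a node that has vertices on both sides of $U$, or an edge of $T\cap\delta(U)$. For a set $Q$ of nodes of one piece, $\sites_U(Q)$ consists of the sites that are nodes in $Q$ or edges with both end nodes in $Q$.
\end{definition}

\begin{lemma}\label{lem:sites}
If a path of $T$ in a piece has no site among its nodes and edges, then all vertices of its nodes lie on the same side of $U$. Moreover, if the piece of $S$ has $s_S$ sites, then $\sum_S\max\{s_S-1,0\}\le|T\cap\delta(U)|$.
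\end{lemma}
\begin{proof}
The first statement is immediate. It implies that $s_S\ge1$ exactly when $U$ splits $S$. If $U$ splits $m\ge1$ sets of $\cL$, then $\sum_Ss_S=(m-1)+|T\cap\delta(U)|$, because each split set other than $V$ is a site in the piece of its parent. Now subtract $m$.
\end{proof}

\section{Constructing a Thin Tree on a Face}\label{sec:face}

The goal of this section is the following theorem.

\begin{theorem}\label{thm:face}
There is an absolute constant $C_1$ such that, for every $x\in\cP(G)$, the minimal face containing $x$ has a tree $T$ with $T\lecut C_1x$.
\end{theorem}

Fix $\cL$, and let $H$ be the union of $k$ edge-disjoint aligned trees, where $k$ exceeds a sufficiently large absolute constant. Set
\[
\gamma=1/\lfloor k^{1/9}\rfloor,\qquad \eps=\gamma^{1/3},\qquad h=\lfloor(1-\eps)k\rfloor\ge k/2.
\]
Most of the work goes into the next lemma.

\begin{lemma}\label{lem:extract}
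There is a weighted graph $D\lecut2H$ such that the edges $e\in H$ with $\Reff_{H+D}(e)\le\eps$ contain $h$ edge-disjoint aligned trees.
\end{lemma}

Section~\ref{sec:merge} defines the partitions and the edges we will improve. Section~\ref{sec:bundles} shows how to improve bundles of nearby edges, and Section~\ref{sec:stars} shows that our edges can be grouped into such bundles. Section~\ref{sec:packing} completes the proofs.

\subsection{The Merging Procedure}\label{sec:merge}

Choose a root node in each piece. In each piece, orient each of the $k$ trees toward the root. We call an edge an \emph{arc} when its orientation matters.

Given $F\subseteq H$, start with every node in a \emph{part} of its own. Apply the following operations, within pieces, for as long as possible.
\begin{enumerate}[(a)]
\item Merge a collection of at least two parts if the graph that $F$ forms on them, with each part contracted, has $h$ edge-disjoint spanning trees.
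\item Merge two parts if at least $k$ edges of $H$ join them.
\end{enumerate}
Call the resulting partition $\Pi(F)$. A part is \emph{non-root} if it does not contain the root of its piece.

\begin{lemma}\label{lem:merge}
The following hold.
\begin{enumerate}[(i)]
\item $\Pi(F)$ does not depend on the order of the merges, and it refines $\Pi(F')$ when $F\subseteq F'$.
\item If $\Pi(F)$ has $n$ non-root parts, then at most $hn$ edges of $F$ join different parts.
\item For any sequence of merges, $H$ has $h$ edge-disjoint aligned trees, in each of which every part arising in the sequence is connected.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Pi'$ be a partition that admits no merge for $F'\supseteq F$. A merge for $F$, applied to a refinement of $\Pi'$, stays inside one part of $\Pi'$. Otherwise the parts of $\Pi'$ that it meets could be merged. This proves (i). Statement (ii) follows from Fact~\ref{fact:nw}, applied in each piece.

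For (iii), each merge supplies $h$ disjoint trees on the parts it merges, and different merges use different edges. After the last merge, the original $k$ trees supply $h$ disjoint trees on the remaining parts of each piece. For each $i\le h$, take the union of the $i$th trees.
\end{proof}

\begin{definition}[Stars]\label{def:star}
Let $Q$ be a nonempty set of nodes of one piece, not containing the root. A set $W\subseteq Q$ is \emph{admissible} for $Q$ if
\begin{enumerate}[(i)]
\item at most $2k/\gamma^2$ edges of $H$ join $W$ to $Q\setminus W$, and
\item at least $k$ arcs have their tail in $W$ and their head outside $Q$.
\end{enumerate}
The set $Q$ itself is admissible. Fix an inclusion-minimal admissible set $W(Q)$, and a set $\sigma(Q)$ of exactly $k$ arcs as in (ii). We call $\sigma(Q)$ the \emph{star} of $Q$.
\end{definition}

For $z\in\cK$ and a \emph{time} $t\in[0,\eps)$, let $\Pi_t=\Pi(\{e:z_e\le\eps+t\})$. Let $n(t)$ be its number of non-root parts, and put $N(z)=\int_0^\eps n(t)\,dt$. Each non-root part $Q$ that occurs does so during an interval $[b_Q,t_Q)$, its \emph{lifetime}. Summing over these parts, define
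\[
w(z)=\sum_Q(t_Q-b_Q)\,\mathbf 1_{\sigma(Q)}.
\]

\begin{lemma}\label{lem:response}
For every $z\in\cK$ there is $z'\in\cK$ with $w(z)^\top z'=O(\gamma kN(z))$.
\end{lemma}

We prove this in the next two subsections.

\subsection{Analysis for Bundles}\label{sec:bundles}

Fix an $\ell_1$-metric $d$. For nonempty $A\subseteq V$, let $\St(A)$ be the least length of a tree in the complete graph on $V$ that contains $A$. The next lemma says that points which add little to a Steiner tree are distributed in a one-dimensional way. It is in the spirit of Jones's traveling salesman theorem~\cite{Jon90}.

\begin{lemma}\label{lem:steiner}
Let $0<r\le R$. Suppose the points of $Z\subseteq V$ are pairwise at distance at least $r$, and are covered by $m$ sets of diameter at most $R$. Then, with $\Delta=\St(A\cup Z)-\St(A)$,
\[
|Z|=O\bigl(\Delta/r+(R/r)(m+|A|)\bigr).
\]
\end{lemma}
\begin{proof}
Let $\Gamma$ be an optimal tree for $A\cup Z$, and let $\Gamma_0$ be its minimal subtree containing $A$. Then $d(\Gamma\setminus\Gamma_0)\le\Delta$ and $d(\Gamma_0)\le\St(A)+\Delta$.

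For $y\in Z$, put $\phi_y(v)=\max\{0,r/4-d(y,v)\}$. The separation of $Z$ gives $\sum_y|\phi_y(u)-\phi_y(v)|\le d(u,v)$ for all $u,v$. If $y$ is at distance at least $r/4$ from every vertex of $\Gamma_0$, then $\phi_y$ drops by $r/4$ along the path from $y$ to $\Gamma_0$. So there are at most $4\Delta/r$ such points. Move each of the other points to a nearest vertex of $\Gamma_0$. The resulting set $Z'$ has pairwise distances at least $r/2$, and it is covered by $m$ sets of diameter at most $2R$.

Let $q=\lceil8R/r\rceil$. The tree $\Gamma_0$ is a union of at most $2|A|$ paths whose interior vertices have degree two and are not in $A$. Along them, choose $p\ge|Z'|/q-2|A|$ edge-disjoint subpaths, each running from a point of $Z'$ to the $q$th next one. Each has length at least $4R$.

If $p\ge1$, delete the edges and interior vertices of these subpaths. This leaves $p+1$ components, each containing a point of $Z'$. Label each component by a covering set that contains such a point. Join the components with equal labels by a forest of $p'\ge p+1-m$ edges, each of length at most $2R$. Then restore $p-p'$ of the subpaths to obtain a tree containing $A$. It is shorter than $\Gamma_0$ by at least $2Rp'$. Hence $p\le m+\Delta/(2R)$, which also holds if $p=0$. Therefore $|Z'|\le q\,(2|A|+m+\Delta/(2R))$.
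\end{proof}

\begin{definition}[Bundles]
A \emph{bundle of scale $t>0$} is a set of at most $k$ edges of $H$ whose end vertices form a set of diameter at most $6t$.
\end{definition}

\begin{lemma}\label{lem:bundles}
Let $w\in\mathbb R_{\ge0}^H$ and $N\ge0$. Suppose that for every $\ell_1$-metric $d$ there are a vector $w'\ge0$ and a family of bundles $B$, with scales $t_B$, such that
\begin{enumerate}[(i)]
\item every edge $e$ with $w_e>w'_e$ lies in a bundle with $t_B\ge w_e-w'_e$,
\item $\sum_ew'_e=O(\gamma kN+\gamma^{-1}d(H)\log k)$, and
\item $\sum_Bt_B|B|=O(kN)$ and $\sum_Bt_B=O(\gamma^{-4}N)$.
\end{enumerate}
Then some $z\in\cK$ has $w^\top z=O(\gamma kN)$.
\end{lemma}
\begin{proof}
We verify the hypothesis of Lemma~\ref{lem:dual} for an $\ell_1$-metric $d_0$. Take $w'$ and the bundles for $d=\gamma^2d_0$. Round the scales up to powers of two, and keep each edge only in one bundle of largest scale containing it. Let $n_i$ be the number of bundles of scale $2^i$, and let $F_i$ be their union.

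Let $Z_i$ be a maximal set of end vertices of $F_i$ with pairwise $d$-distances at least $\gamma^42^i$. For each $e\in F_i$ and each end $u$ of $e$, add to $D$ an edge of weight $1/\gamma$ from $u$ to a nearest point $c_i(u)\in Z_i$, omitting loops. Then
\[
d_0(D)\le\sum_i2\gamma\,2^i|F_i|=O(\gamma kN).
\]

To bound resistances, consider the network on $Z_i$ that has, for each $e=uv\in F_i$, a private path from $c_i(u)$ to $c_i(v)$ with three edges of resistances $\gamma,1,\gamma$. Identifying the inner vertices of this path with $u$ and $v$, for every $e$, gives a subnetwork of $H+D$. Let $\rho\in[0,\infty]$ be the resistance between $c_i(u)$ and $c_i(v)$ in the network without the path of $e$. Then
\[
\Reff_{H+D}(e)\le\frac{2\gamma+\rho}{1+2\gamma+\rho}\le2\gamma+\frac{\rho}{1+2\gamma+\rho}.
\]
If we regard each path as a single edge, the last fraction is its conductance times its effective resistance. Foster's theorem therefore gives
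\begin{equation}\label{eq:foster}
\sum_{e\in F_i}\Reff_{H+D}(e)\le2\gamma|F_i|+|Z_i|.
\end{equation}

It remains to bound $|Z_i|$. Let $g=\lceil\log_2(4k)\rceil$. Let $A_i$ consist of one fixed vertex and all end vertices of $F_i,F_{i+g},F_{i+2g},\dots$. When $F_i\ne\emptyset$, Lemma~\ref{lem:steiner} with $A=A_{i+g}$ gives
\[
2^i|Z_i|=O(\gamma^{-4})\bigl(\St(A_i)-\St(A_{i+g})+2^in_i+2^i(|A_{i+g}|-1)\bigr).
\]
The differences of Steiner lengths sum to at most $g\St(V)\le g\,d(H)/k$. Since $|A_{i+g}|-1\le2k\sum_{s\ge1}n_{i+sg}$, the last terms sum to at most $\sum_i2^in_i=O(\gamma^{-4}N)$. Thus $\sum_i2^i|Z_i|=O(d(H)+\gamma^{-8}N)$, and $\gamma^{-8}\le\gamma k$.

Combining this with (i)--(iii), with \eqref{eq:foster}, and with $\Reff_{H+D}(e)\le1$, we get
\[
d_0(D)+\sum_ew_e\Reff_{H+D}(e)=O(\gamma kN)+O(\gamma\log k)\,d_0(H).
\]
For large $k$, the last term is at most $d_0(H)$.
\end{proof}

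\subsection{Extending the Analysis to Stars}\label{sec:stars}

\begin{proof}[Proof of Lemma~\ref{lem:response}]
Write $N=N(z)$. Fix an $\ell_1$-metric $d$ with measure $\mu$. We will find $w'$ and bundles as in Lemma~\ref{lem:bundles}. Sums over $Q$ range over the non-root parts that occur in some $\Pi_t$. These parts form a laminar family, and $Q\subsetneq Q'$ implies $t_Q\le b_{Q'}$. The parts with $t_Q>t$ are unions of non-root parts of $\Pi_t$, so there are at most $2n(t)$ of them. Hence
\begin{equation}\label{eq:life}
\sum_Qt_Q\le2N.
\end{equation}

All the partitions $\Pi_t$ arise along a single sequence of merges. Let $T$ be one of the $h$ trees given by Lemma~\ref{lem:merge}(iii). Let $j(Q)$ be the number of edges of $T$ between $W(Q)$ and $Q\setminus W(Q)$. Averaged over the $h$ trees, $d(T)$ is at most $2d(H)/k$, and $j(Q)$ is at most $4/\gamma^2$. By Markov's inequality we can fix $T$ with
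\begin{equation}\label{eq:T}
d(T)=O(d(H)/k),\qquad\sum_Qt_Q\,j(Q)=O(N/\gamma^2).
\end{equation}
Sites and paths now refer to $T$, within a piece.

Call $Q$ \emph{lasting} if $t_Q-b_Q\ge\gamma t_Q$. Let $\deg(Q)$ be the number of edges of $T$ with exactly one end node in $Q$. Exactly $n(t)$ edges of $T$ join different parts of $\Pi_t$, so
\begin{equation}\label{eq:deg}
\sum_{Q\text{ lasting}}t_Q\deg(Q)\le2N/\gamma.
\end{equation}

The \emph{cells} of $Q$ are the components that $T$ induces on $W(Q)$. There are at most $\max\{1,j(Q)\}$ of them. A set $U\subseteq V$ \emph{breaks} a lasting part $Q$ if it separates the tail vertices of two arcs of $\sigma(Q)$ whose tail nodes lie in the same cell. By Lemma~\ref{lem:sites}, the path between these nodes then contains a site. A part $Q'$ is \emph{far above} $Q$ if it is lasting, contains $Q$, and has $b_{Q'}\ge k^2t_Q$. A set $U$ that breaks $Q$ is called
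\begin{itemize}
\item \emph{harmless} for $Q$, if $\sites_U(Q)$ contains every site of $U$ in the piece;
\item \emph{inherited} by $Q$, if it is not harmless and it breaks some $Q'$ far above $Q$ with $\sites_U(Q')=\sites_U(Q)$;
\item \emph{charged} to $Q$, otherwise.
\end{itemize}

\begin{claim}\label{cl:charged}
$\sum_Q\mu\{U:U\text{ is charged to }Q\}=O(\gamma^{-1}d(T)\log k)$.
\end{claim}
\begin{proof}
Fix $U$ and a piece with $s\ge1$ sites. The sets $\sites_U(Q)$ form a laminar family, so at most $2(s-1)$ of them are nonempty proper subsets of the set of sites. Fix one of these. The lasting parts that are broken by $U$ and have this set of sites form a chain. Let $Q'$ be the largest. Any other member $Q$ to which $U$ is charged satisfies $t_Q\le b_{Q'}<k^2t_Q$. Along a chain of lasting parts, $t_Q$ grows by a factor of at least $1/(1-\gamma)$ at each step. So $U$ is charged to $O(\gamma^{-1}\log k)$ members of the chain. Sum over the pieces using Lemma~\ref{lem:sites}, and integrate over $U$.
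\end{proof}

Call a lasting part $Q$ \emph{stretched} if the sets it inherits have measure greater than $t_Q$. Suppose $Q$ inherits $U$, and let $Q'$ be as in the definition. Some path inside $W(Q')$ contains a site of $U$, and this site lies in $Q$. So $W(Q')$ meets $Q$. For a stretched part $Q$, let $Q^*$ be the smallest part far above $Q$ for which $W(Q^*)$ meets $Q$. Then
\begin{equation}\label{eq:private}
\sites_U(Q^*)=\sites_U(Q)\qquad\text{for every }U\text{ inherited by }Q.
\end{equation}
Call $Q$ \emph{bad} if it is stretched and at least $\gamma k$ arcs of $\sigma(Q)$ have their head outside $Q^*$. The next claim is where we use operation (b) and the minimality in Definition~\ref{def:star}.

\begin{claim}\label{cl:bad}
$k\sum_{Q\text{ bad}}(t_Q-b_Q)=O(\gamma kN+d(H))$.
\end{claim}
\begin{proof}
We count the bad parts of $\Pi_t$ for a fixed $t>0$. Let $\cQ_t$ be the set of lasting parts $Q'$ with $b_{Q'}\ge k^2t$. Each is a union of parts of $\Pi_t$, and $\cQ_t$ contains every part that is far above a part of $\Pi_t$.

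For each $Q'\in\cQ_t$, mark the tail nodes of $\sigma(Q')$. Also mark both end nodes of every edge of $T$ that has exactly one end node in $W(Q')$. The number of marked nodes is at most
\[
M(t)=\sum_{Q'\in\cQ_t}\bigl(k+2j(Q')+2\deg(Q')\bigr).
\]
A part $Q'$ belongs to $\cQ_t$ only if $t\le t_{Q'}/k^2$. So \eqref{eq:life}--\eqref{eq:deg} give $\int M(t)\,dt=O(N/k)$.

In each piece, contract the parts of $\Pi_t$ in $T$. Let $\Gamma$ be the smallest subforest that connects, within each piece, all parts containing marked nodes. Call a part \emph{special} if it contains a marked node or has degree at least three in $\Gamma$. There are at most $2M(t)$ special parts. They divide $\Gamma$ into at most $2M(t)$ paths with no special interior part, which we call \emph{corridors}.

Let $Q\in\Pi_t$ be stretched and not special, and suppose it inherits $U$ through $Q'\in\cQ_t$. The two tails in $\sigma(Q')$ that $U$ separates lie in marked nodes, hence outside $Q$. The path between them contains a site, and all its sites lie in $Q$. Therefore $Q$ is an interior part of a corridor, and the outer end nodes of the two corridor edges at $Q$ lie on opposite sides of $U$. With \eqref{eq:private} and Lemma~\ref{lem:sites}, this gives:
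\begin{itemize}
\item[$(*)$] If a path inside $Q^*$ uses both corridor edges at $Q$, then its end nodes lie on opposite sides of every set inherited by $Q$. So any edge $e$ joining these nodes has $d(e)>t_Q>t$.
\end{itemize}

Let $\pi$ be a corridor with a bad interior part. Its interior contains no marked node. So for each $Q'\in\cQ_t$, the set $W(Q')$ contains either all of the interior or none of it. Let $Q_\pi$ be the smallest $Q'\in\cQ_t$ for which it contains all of it. Then $Q_\pi\subseteq Q^*$ for every bad interior part $Q$ of $\pi$.

Set aside the special parts, and the first and last bad interior parts of each corridor. These are at most $6M(t)$ parts. Every other bad part $Q$ has a previous bad part $Q^-$ and a next bad part $Q^+$ in the interior of its corridor $\pi$. Say that a part of the same piece is \emph{near} $Q$ if its closest part in $\Gamma$, along $T$, lies between $Q^-$ and $Q^+$ inclusive. A part is near at most three bad parts, and the pieces in question contain at most $2n(t)$ parts. So at most $6\gamma n(t)$ bad parts have more than $1/\gamma$ parts near them. Set these aside too. Finally, let $\lambda(t)$ be the number of edges $e\in H$ with $d(e)>t$. Set aside the at most $2\lambda(t)/k$ parts incident to more than $k$ such edges.

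Let $Q$ be a remaining bad part, on the corridor $\pi$. Consider an edge from $Q$ to a part inside $Q_\pi$ that is not near $Q$. The path between its end nodes stays inside $Q_\pi$, and uses both corridor edges at $Q^-$ or both at $Q^+$. By $(*)$ the edge has length greater than $t$, so there are at most $k$ such edges. Since operation (b) does not apply to $\Pi_t$, fewer than $k$ edges join $Q$ to each other part near it. In total, at most $k+k/\gamma\le2k/\gamma$ edges join $Q$ to $Q_\pi\setminus Q$. On the other hand, at least $\gamma k$ arcs go from $Q$ to nodes outside $Q_\pi$.

Suppose more than $1/\gamma$ remaining bad parts have the same $Q_\pi$. The union of exactly $1/\gamma$ of them is then admissible for $Q_\pi$, and is a proper subset of $W(Q_\pi)$. This contradicts minimality. So at most $|\cQ_t|/\gamma\le M(t)$ bad parts remain.

Altogether, $\Pi_t$ has at most $7M(t)+6\gamma n(t)+2\lambda(t)/k$ bad parts. Multiply by $k$ and integrate, using $\int\lambda(t)\,dt\le d(H)$.
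\end{proof}

We now discard some arcs from the stars. Discarding $e$ from $\sigma(Q)$ adds $t_Q-b_Q$ to $w'_e$. First, discard all of $\sigma(Q)$ in each of the following cases.
\begin{itemize}
\item $Q$ is not lasting, or $j(Q)>\gamma^{-3}$. By \eqref{eq:life} and \eqref{eq:T}, this adds $O(\gamma kN)$ in total.
\item The sets charged to $Q$ have measure greater than $t_Q$. By Claim~\ref{cl:charged} and \eqref{eq:T}, this adds $O(\gamma^{-1}d(H)\log k)$.
\item $Q$ is bad. By Claim~\ref{cl:bad}, this adds $O(\gamma kN+d(H))$.
\end{itemize}
From each remaining star $\sigma(Q)$, discard the arcs with $d(e)>t_Q$. The parts containing the tail of $e$ have disjoint lifetimes, so this adds at most $d(e)$ to $w'_e$. If $Q$ is stretched, also discard the fewer than $\gamma k$ arcs with head outside $Q^*$. This adds at most $\gamma kN$ in total. Condition (ii) of Lemma~\ref{lem:bundles} follows.

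Group the surviving arcs of $\sigma(Q)$ by the cell containing the tail, and by the edge through which the path from tail to head leaves $Q$. We claim that each group is a bundle of scale $t_Q$. Let $e,e'$ be arcs of one group, and let $U$ separate their tail vertices while cutting neither arc. Then $U$ breaks $Q$ and separates the head vertices. So the path between the head nodes contains a site. This path avoids $Q$, so $U$ is not harmless. If $Q$ is stretched, the path lies in $Q^*$, so by \eqref{eq:private} $U$ is not inherited.

Thus every set separating the two tails cuts $e$, or cuts $e'$, or is charged to $Q$, or is inherited by $Q$ while $Q$ is not stretched. Each of these four families has measure at most $t_Q$. The tails are therefore within distance $4t_Q$, and all end vertices of the group are within distance $6t_Q$, as claimed.

A star gives at most $\gamma^{-3}\deg(Q)$ bundles, with at most $k$ edges in total. So \eqref{eq:life} and \eqref{eq:deg} give condition (iii). Finally, let $Q$ be the largest part in whose star $e$ survives. Disjointness of lifetimes gives $w(z)_e-w'_e\le t_Q$, which is condition (i).
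\end{proof}

\subsection{Constructing the Full Packing}\label{sec:packing}

\begin{proof}[Proof of Lemma~\ref{lem:extract}]
The map $z\mapsto w(z)$ is continuous. Indeed, changing each coordinate of $z$ by at most $\theta$ changes $\Pi_t$ only for a set of times of measure at most $2\theta|H|$. By Brouwer's theorem, some $z\in\cK$ equals the Euclidean projection of $z-w(z)$ onto $\cK$. This $z$ minimizes $z'\mapsto w(z)^\top z'$ over $\cK$. Lemma~\ref{lem:response} then gives $w(z)^\top z=O(\eps^3kN(z))$.

The stars of the non-root parts of $\Pi_t$ consist of $kn(t)$ distinct edges joining different parts. By Lemma~\ref{lem:merge}(ii), at least $(k-h)n(t)\ge\eps kn(t)$ of them have $z_e>\eps$. So $w(z)^\top z\ge\eps^2kN(z)$. For large $k$ this forces $N(z)=0$. Since $n(t)$ is constant for small $t\ge0$, we get $n(0)=0$. In other words, the procedure for $F=\{e:z_e\le\eps\}$ merges every piece into a single part.

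It remains to deal with the merges of type (b) in this run. For the $i$th such merge, choose a set $B_i$ of $k$ edges joining the two parts. These sets are disjoint. We claim that some $z'\in\cK$ has $z'(B_i)=O(\gamma k)$ for all $i$. By the minimax theorem, it suffices to find $z'$ with $w^\top z'=O(\gamma k)$ for each $w=\sum_it_i\mathbf 1_{B_i}$ with $t_i\ge0$ and $\sum_it_i=1$. We use Lemma~\ref{lem:bundles} with $N=1$.

Given $d$, choose $T$ from Lemma~\ref{lem:merge}(iii) with $d(T)\le2d(H)/k$. Let $m_i$ be the measure of the sets $U$ that have a site in each of the two parts of the $i$th merge. For a fixed $U$, induction shows that a part with $s\ge1$ sites is formed using at most $s-1$ such merges. So Lemma~\ref{lem:sites} gives $\sum_im_i\le d(T)$.

Discard $B_i$ if $m_i\ge t_i$, and otherwise discard its edges with $d(e)>t_i$. The discarded weight is at most $k\,d(T)+d(H)\le3d(H)$. If $U$ has one edge of $B_i$ entirely on each side, then it has a site in both parts. So the end vertices of the surviving edges of $B_i$ have diameter at most $3t_i$, and these edges form a bundle of scale $t_i$. This proves the claim.

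At most $O(\gamma k/\eps)\le\eps k$ edges of $B_i$ have $z'_e>\eps$, so at least $h$ have $z'_e\le\eps$. Now build $h$ aligned trees as in Lemma~\ref{lem:merge}(iii), using these edges for the merges of type (b) and edges of $F$ for those of type (a). Take $D$ to be the sum of the graphs witnessing $z\in\cK$ and $z'\in\cK$.
\end{proof}

Given Lemma~\ref{lem:extract}, the sparsification step of~\cite{Ope26a} goes through with only notational changes. We give the details in Appendix~\ref{app}.

\begin{lemma}\label{lem:halve}
There is an absolute constant $k_0$ such that every union $H$ of $k\ge k_0$ edge-disjoint aligned trees contains a union $H'$ of $k'$ edge-disjoint aligned trees, where $1\le k'\le k/2$ and
\[
H'/k'\lecut\bigl(1+O(k^{-1/54})\bigr)H/k.
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:face}]
Take $\cL$ from Fact~\ref{fact:face}, and write $x=\sum_i\alpha_iT_i$ as a convex combination of aligned trees. For a large integer $m$, let $H$ consist of $\lfloor m\alpha_i\rfloor$ separate copies of each $T_i$. Then $H$ is a union of $k\ge m/2$ aligned trees, and $H/k\lecut2x$.

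Apply Lemma~\ref{lem:halve} until fewer than $k_0$ trees remain. The number of trees at least halves at each step, so the product of the error factors is $O(1)$. Any remaining tree $T$ is aligned, lies in the support of $x$, and satisfies $T\lecut O(k_0)\,x$.
\end{proof}

\section{Preserving the Marginals}

\subsection{Thinning a Random Sample}

The following lemma allows arbitrary weights. Its constant does not depend on the number of scales among them.

\begin{lemma}\label{lem:sample}
There is an absolute constant $C_2$ with the following property. Let $P$ be a spanning tree on $V$, and let $X$ be a set of edges with weights $p\ge0$. Color the edges of $X$ red or blue, independently and uniformly, and let $R$ and $B$ be the color classes. For each coloring one can choose $R'\subseteq R$ with $R'\lecut C_2(P+B)$, so that $\E\,p(R\setminus R')\le p(X)/10$.
\end{lemma}
\begin{proof}
Treat the edges of $P$ as distinct from those of $X$. Drop the edges of weight zero, round the other weights up to powers of two, and rescale so that they lie in $\{2^0,\dots,2^J\}$ with $2^J$ attained. Let $\Omega$ be the new total weight. It suffices to lose at most $\Omega/20$ in expectation. Let $X_j$ be the set of edges of weight $2^j$, and let $V_j$ be the set of ends of edges of weight at least $2^j$. Put $q=2^{20}$.

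\medskip\noindent\emph{Exchanging blue edges into the tree.}
We build trees $P_0,\dots,P_J\subseteq P\cup B$, where $P_j$ contains $V_j$ and has all its leaves in $V_j$. Let $P_0$ be the minimal subtree of $P$ containing $V_0$.

The \emph{segments of level $j$} are the maximal paths of $P_j$ whose interior vertices have degree two and are not in $V_j$. There are at most $2|V_j|$ of them. Give each the weight $2^j$. The segments of all levels then have total weight at most $8\Omega$. The construction below ensures that each segment of level $j$ is either contained in one segment of level $j+1$, its \emph{parent}, or is edge-disjoint from all later trees. The \emph{mass} of a segment is the total weight of its descendants, itself included. A segment of level $j$ is \emph{light} if its mass is at most $q2^j$, and \emph{heavy} otherwise.

Removing the edges and interior vertices of the heavy segments from $P_j$ leaves components that we call \emph{clusters}. The heavy segments form a tree on the clusters. Regard $X_j$ as a graph on the clusters, and let $\rho_j$ be its rank, that is, the size of its largest forest. Take a largest forest of blue edges in this graph. Complete it to a spanning tree on the clusters using heavy segments, and \emph{delete} the other heavy segments. If $j<J$, let $P_{j+1}$ be the minimal subtree of the result that contains $V_{j+1}$. The new edges have their ends in $V_j$, so the segments are nested as promised.

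The clusters of level $j$ depend only on the colors of $X_0,\dots,X_{j-1}$. Given those colors, at least $\rho_j/2$ segments of level $j$ are deleted in expectation. Deleted segments have no parent, so their masses sum to at most $8\Omega$. Hence
\begin{equation}\label{eq:rank}
\E\sum_j2^j\rho_j\le16\Omega/q.
\end{equation}

\medskip\noindent\emph{Grouping the ends.}
In each cluster of level $j$, take a closed walk that traverses every edge twice. List the ends of the edges of $X_j$, with multiplicity, in order of first visit. Divide the list into consecutive groups of size $q$, where the last may be smaller. Move each end to the first vertex of its group along the tree path, which we call its \emph{route}. Routes are unions of light segments of level $j$, and each such segment lies on at most $2q$ routes.

Let $X_j(U)$ be the set of edges of $X_j$ that cross $U$ after their ends are moved. As a graph on the groups, $X_j$ has rank at most $r_j=\rho_j+2|X_j|/q$. So there are at most $2^{r_j}$ different sets $X_j(U)$, and they do not depend on the colors of $X_j$. Put
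\[
\Delta_j=\max_U\bigl(|R\cap X_j(U)|-|B\cap X_j(U)|\bigr).
\]
The expected maximum of $m$ sums, each of at most $n$ independent uniform signs, is at most $\sqrt{2n\ln m}$. So given the earlier colors, $\Delta_j$ has expectation at most $\sqrt{2|X_j|r_j}$. By Cauchy--Schwarz and \eqref{eq:rank},
\begin{equation}\label{eq:disc}
\E\sum_j2^j\Delta_j\le\sqrt{2\Omega\,(16\Omega/q+2\Omega/q)}=6\Omega/\sqrt q.
\end{equation}

\medskip\noindent\emph{Limiting the reuse of segments.}
Call a light segment \emph{crowded} if it has more than $q^3$ light ancestors, itself included. Multiply the weight of each segment by its number of light ancestors, and sum. The result is the total mass of the light segments, which is at most $8q\Omega$. So the crowded segments have total weight at most $8\Omega/q^2$.

Call an edge of $X_j$ \emph{spoiled} if one of its two routes uses a crowded segment of level $j$. Let $s_j$ be the number of spoiled edges in $X_j$. Then
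\begin{equation}\label{eq:spoiled}
\sum_j2^js_j\le16\Omega/q.
\end{equation}
Let $F_j$ be the union of the light segments of level $j$ that are not crowded. The segments containing a given edge form a chain, so $\sum_jF_j\le q^3(P+B)$.

\medskip\noindent\emph{Choosing the red edges.}
Let $B_j$ be the set of unspoiled blue edges of $X_j$. Start with $R_j=R\cap X_j$. While some $U$ has
\[
|R_j\cap X_j(U)|>2|B_j\cap X_j(U)|,
\]
remove $X_j(U)$ from $R_j$. Let $Y$ be the union of the sets $X_j(U)$ used. The removed edges are $R\cap Y$, and
\[
|R\cap Y|\ge2|B_j\cap Y|\ge2|B\cap Y|-2s_j.
\]
Let $U'$ be the symmetric difference of a uniformly random subfamily of the sets $U$ used. Then $X_j(U')\subseteq Y$, and it contains each edge of $Y$ with probability $1/2$. So $|R\cap Y|-|B\cap Y|\le2\Delta_j$. The two inequalities give $|R\cap Y|\le4\Delta_j+2s_j$.

Finally, remove the spoiled edges from $R_j$, and put $R'=\bigcup_jR_j$. By \eqref{eq:disc} and \eqref{eq:spoiled}, the expected weight lost is at most $(24/\sqrt q+48/q)\Omega<\Omega/20$.

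After the ends are moved, $R_j$ crosses each cut at most twice as often as $B_j$ does. Moving an edge changes whether it crosses a cut only if one of its routes crosses that cut. Therefore $R_j\lecut2B_j+4qF_j$. Summing over $j$ gives $R'\lecut(2+4q^4)(P+B)$.
\end{proof}

\subsection{Constructing the Full Distribution}

We use a standard fact about matroids~\cite{CVZ14}. Suppose $y$ lies in the independent set polytope of a matroid, $p\ge0$, and $R$ contains each element $e$ independently with probability $y_e$. Then the maximum weight of an independent subset of $R$ has expectation at least $(1-1/\mathrm e)\,p^\top y$.

\begin{lemma}\label{lem:prize}
There is an absolute constant $C_3$ such that, for every $y\in\cP(G)$ and $p\in\mathbb R^E_{\ge0}$, the minimal face containing $y$ has a tree $T$ with $T\lecut C_3y$ and $p(T)\ge p^\top y/10$.
\end{lemma}
\begin{proof}
Let $P\lecut C_1y$ be the tree on this face given by Theorem~\ref{thm:face}. Let $X$ contain each edge $e$ independently with probability $y_e$, and apply Lemma~\ref{lem:sample}. Given $R$, an edge $e\notin R$ is blue with probability $(y_e/2)/(1-y_e/2)\le y_e$. Hence
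\[
\E[R'\mid R]\lecut C_2(P+y).
\]
Let $A=\{e\in R:\Pr[e\in R'\mid R]\ge1/2\}$. Then $A\lecut2C_2(C_1+1)y$ for every outcome, and
\[
\E\,p(R\setminus A)\le2\,\E\,p(R\setminus R')\le p^\top y/5.
\]
Let $I$ be a maximum weight subset of $R$ that is independent in the matroid of Fact~\ref{fact:face}. Since $R$ is an independent sample with marginals $y/2$, we have $\E\,p(I)\ge\frac3{10}p^\top y$. So for some outcome, $p(A\cap I)\ge p^\top y/10$. Extend $A\cap I$ to a basis $T$ using edges of $P$.
\end{proof}

The last step is the Lagrangian reduction of Blauth and Zenklusen~\cite{BZ26}. They state it for algorithms, so we include the short proof of the existence version.

\begin{mainagain}[restated]
Every $x\in\cP(G)$ is a convex combination of spanning trees $T$ with $T\lecut Cx$, where $C$ is an absolute constant.
\end{mainagain}
\begin{proof}
Let $C=10C_3$. By the separation theorem, it suffices to find, for each $c\in\mathbb R^E$, a tree $T\lecut Cx$ with $c(T)\le c^\top x$.

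Let $y$ minimize $c^\top y$ over $\{y\in\cP(G):y\le10x\}$. By linear programming duality, there is $p\ge0$ such that $y$ minimizes $(c+p)^\top y$ over all of $\cP(G)$, and $p^\top y=10\,p^\top x$. Take $T$ from Lemma~\ref{lem:prize}. Then $T\lecut C_3y\le Cx$ and $p(T)\ge p^\top x$. Since $T$ lies on the minimal face containing $y$, it also minimizes $c+p$ over $\cP(G)$. Therefore
\[
c(T)\le(c+p)^\top x-p(T)\le c^\top x.\qedhere
\]
\end{proof}

\appendix
\section{The Halving Step from Prior Work}\label{app}

The argument here is that of~\cite{Ope26a}, with the second system of vectors built separately in each piece. We use two published results. The first is a form of the Kadison--Singer theorem.

\begin{fact}[\cite{KLS20}]\label{fact:kls}
For any finite family of real vectors $v_e$, there are signs $s_e\in\{\pm1\}$ with
\[
\Bigl\|\sum_es_ev_ev_e^\top\Bigr\|\le4\Bigl\|\sum_e(v_ev_e^\top)^2\Bigr\|^{1/2}.
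\]
\end{fact}

\begin{fact}[\cite{AGMOS17}]\label{fact:entropy}
Let $y$ be a point of a spanning tree polytope with positive coordinates, and let $\eps>0$. There are positive edge weights $\lambda$ such that the marginals $\lambda_e\Reff_\lambda(e)$ of the $\lambda$-weighted random spanning tree are at most $(1+\eps)y_e$.
\end{fact}

\begin{proof}[Proof of Lemma~\ref{lem:halve}]
Take $D$ from Lemma~\ref{lem:extract}, and let $H_0$ be the union of the $h$ aligned trees it provides. We write $L_a$ for the Laplacian of a weighted graph $a$, and invert Laplacians on their ranges.

For $e\in H_0$ with signed incidence vector $\chi_e\in\mathbb R^V$, put $f_e=L_{H+D}^{-1/2}\chi_e$. Then $\|f_e\|^2\le\eps$ and $\sum_ef_ef_e^\top\preceq I$.

Next, apply Fact~\ref{fact:entropy} in each piece of $H_0$, to the point with all coordinates $1/h$. Let $\widehat L$ be the $\lambda$-weighted Laplacian of the disjoint union of the pieces. Let $\widehat\chi_e$ be the signed incidence vector of $e$ in that graph, and put $u_e=\sqrt{\lambda_e}\,\widehat L^{-1/2}\widehat\chi_e$. Then $\|u_e\|^2\le(1+\eps)/h\le\eps$, and $\sum_eu_eu_e^\top=I$ on the span of these vectors.

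The stacked vectors $v_e=(f_e,u_e)$ satisfy $\|v_e\|^2\le2\eps$ and $\sum_ev_ev_e^\top\preceq2I$. By Fact~\ref{fact:kls}, there is $H_1\subseteq H_0$ with
\[
\Bigl\|\sum_{e\in H_1}v_ev_e^\top-\frac12\sum_{e\in H_0}v_ev_e^\top\Bigr\|\le4\sqrt\eps.
\]
The first diagonal block gives $L_{H_1}\preceq\frac12L_{H_0}+4\sqrt\eps\,L_{H+D}$. Evaluating on indicator vectors yields $H_1\lecut(\frac12+12\sqrt\eps)H$.

The second block gives $\sum_{e\in H_1}u_eu_e^\top\succeq(\frac12-4\sqrt\eps)I$. Consider a partition of one piece into $r$ parts. Within the span of the vectors $u_e$ of that piece, the subspace orthogonal to those of the non-crossing edges has dimension at least $r-1$. Taking the trace on this subspace shows that at least $(\frac12-4\sqrt\eps)(r-1)h/(1+\eps)$ edges of $H_1$ cross the partition. By Fact~\ref{fact:nw}, $H_1$ contains
\[
k'=\Bigl\lfloor\bigl(\tfrac12-4\sqrt\eps\bigr)\frac h{1+\eps}\Bigr\rfloor=\bigl(1-O(\sqrt\eps)\bigr)\frac k2
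\]
edge-disjoint spanning trees of every piece. These combine into $k'$ aligned trees, and we let $H'$ be their union. Since $\sqrt\eps=O(k^{-1/54})$, the lemma follows.
\end{proof}

\end{document}
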